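\documentclass[11pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
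\DeclareMathOperator{\covol}{covol}

\title[Shrinking intervals and the spectrum of a box]{Values of quadratic forms in shrinking intervals and the pair correlation of boxes in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative Oppenheim theorem for the forms $\alpha_1y_1z_1+\dots+\alpha_dy_dz_d$ at integral vectors of size $T$, in which the target interval may lie anywhere and may be as short as $T^{2-d}$. We deduce the Berry--Tabor conjecture for the pair correlation of the Dirichlet eigenvalues of a rectangular box in any dimension $d\ge2$, under an explicit Diophantine condition that is sharp apart from its endpoint. For a box with algebraic edge lengths $l_i$ the answer is complete: the pair correlation is Poissonian if and only if, for each $s\ge1$, any $s$ of the numbers $l_i^{-2}$ span a $\QQ$-vector space of dimension greater than $s/2$. Individual boxes were treated by Eskin, Margulis and Mozes for $d=2$, and by Kim, Marklof and Welsh for $d=3$ under a stronger hypothesis.
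\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification 2020:} \texttt{11P21, 11N37, 11J25, 81Q50}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Margulis' solution \cite{Mar} of the Oppenheim conjecture, an irrational non-degenerate indefinite quadratic form $\q$ in $n\ge3$ variables takes a dense set of values on $\ZZ^n$. Building on a lower bound of Dani and Margulis \cite{DM}, Eskin, Margulis and Mozes \cite{EMM} showed that volume predicts how often a fixed interval $I$ is hit:
\begin{equation}\label{qOpp}
\#\{v\in\ZZ^n:|v|<T,\ \q(v)\in I\}\sim C(\q)\,|I|\,T^{n-2},
\end{equation}
unless the signature is $(2,2)$ or $(2,1)$. In these two signatures one needs a Diophantine condition, and the rational isotropic subspaces have to be removed \cite{EMM2,Kim}.

One would like to know how thin the region can be made before volume stops giving the right answer. Han, Lim and Mallahi-Karai \cite{HLM} proved that the prediction survives when a linear form is also confined to a fixed interval. Their question is the starting point of this paper, but we thin the region in a different way, by letting $I$ shrink as $T$ grows. This is what the main application of \eqref{qOpp}, to the statistics of eigenvalues, requires in dimension greater than two.

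\subsection{Shrinking intervals and the spectrum of a box}
Let $d\ge2$ and $\NN=\{1,2,\dots\}$. The Dirichlet eigenvalues of a box in $\RR^d$ with edge lengths $l_1,\dots,l_d$ are the numbers
\[
Q_\alpha(m)=\alpha_1m_1^2+\dots+\alpha_dm_d^2,\qquad m\in\NN^d,\qquad \alpha_i=\pi^2/l_i^2 .
\]
Put $\xi(x)=\vol\{x'\in\RR_{>0}^d:Q_\alpha(x')\le Q_\alpha(x)\}$. This is a constant multiple of $Q_\alpha(x)^{d/2}$, and the numbers $\xi(m)$ have mean spacing one. Their pair correlation is
\[
\mathcal R(X,I)=\frac1X\,\#\{(m,m')\in\NN^d\times\NN^d: m\ne m',\ \xi(m)\le X,\ \xi(m')-\xi(m)\in I\}.
\]
It is called \emph{Poissonian} if $\mathcal R(X,I)\to|I|$ as $X\to\infty$ for every bounded interval $I$. The conjecture of Berry and Tabor \cite{BT} predicts this for boxes of generic shape.

The substitution $y=m'-m$, $z=m'+m$ turns $Q_\alpha(m')-Q_\alpha(m)$ into the form
\[
\q_\alpha(y,z)=\alpha_1y_1z_1+\dots+\alpha_dy_dz_d
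\]
of signature $(d,d)$. Eigenvalues of size $T^2$ are on average about $T^{2-d}$ apart. We therefore need \eqref{qOpp} for $\q_\alpha$ with $|I|\asymp T^{2-d}$.

\begin{question}\label{question}
For which $\alpha$ are the values of $\q_\alpha$ distributed according to volume on intervals of length $T^{2-d}$? Which boxes have Poissonian pair correlation?
\end{question}

At this scale the expected count has order $T^d$, the square root of the number of vectors available. It is also the order of the number of \emph{trivial} vectors, by which we mean those with $y_iz_i=0$ for all $i$.

Results for almost all flat or rectangular tori were obtained by Sarnak \cite{Sar}, VanderKam \cite{Van}, and Blomer and Li \cite{BL}. For individual boxes, the case $d=2$ was settled in \cite{EMM2} when $\alpha_1/\alpha_2$ is neither rational nor Liouville, and Lindenstrauss, Mohammadi and Wang \cite{LMW} obtained a power saving. Kim, Marklof and Welsh \cite{KMW} recently treated $d=3$, assuming that every ratio $\alpha_i/\alpha_j$ with $i\ne j$ has irrationality exponent sufficiently close to $2$. They leave $d\ge4$ open. These three papers rely on unipotent flows. The effective estimates of Buterus, G\"otze, Hille and Margulis \cite{BGHM} allow shrinking intervals for general forms, but do not reach the scale of Question \ref{question}.

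\subsection{Statement of results}
Let $W\ne0$ be a rational subspace of $\RR^d$. Denote by $H(W)$ the covolume of $W\cap\ZZ^d$ in $W$, by $s(W)$ the number of coordinates that do not vanish identically on $W$, and by $\alpha_W$ the orthogonal projection of $\alpha$ onto $W$. We call $W$ \emph{large} if $W\ne\RR^d$ and $2\dim W\ge s(W)$. Consider the condition
\begin{equation}\label{Dio}
\inf_{W\text{ large}}\ H(W)^d\,|\alpha_W|^{\,2\dim W-s(W)+\eta}>0 .
\end{equation}
Let $\D_d$ be the set of $\alpha\in\RR^d$ that satisfy \eqref{Dio} for some $\eta>0$. The coordinate axes are large, so such a vector has no zero entry. We will see that $\D_d$ has full measure.

By a \emph{rectangle} we mean a product of bounded intervals. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\alpha\in\D_d$. For $T\ge3$, a rectangle $\Omega\subseteq[-T,T]^{2d}$ and a bounded interval $I\subseteq\RR$, the number of non-trivial $v\in\ZZ^{2d}\cap\Omega$ with $\q_\alpha(v)\in I$ equals
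\[
\vol\{v\in\Omega:\q_\alpha(v)\in I\}+O\left(\frac{T^d+|I|\,T^{2d-2}}{(\log T)^{1/(400d)}}\right).
\]
The implied constant depends only on $\alpha$.
\end{theorem}

For $\Omega=[-T,T]^{2d}$ and $I\subseteq[-cT^2,cT^2]$ with $c=c(\alpha)$ small, the volume has order $|I|T^{2d-2}$. So we get an asymptotic formula for intervals of length $T^{2-d}$, and even for slightly shorter ones.

\begin{theorem}\label{thm:BT}
Let $d\ge2$ and $\alpha\in\RR_{>0}^d$.
\begin{enumerate}
\item If \eqref{Dio} holds for some $\eta>0$, then the pair correlation is Poissonian. In fact, for every bounded interval $I$ and $X\ge3$,
\[
\mathcal R(X,I)=|I|+O_{\alpha,I}\big((\log X)^{-1/(1000d^2)}\big).
\]
\item If the pair correlation is Poissonian, then $\alpha_W\ne0$ for every large $W$, and \eqref{Dio} holds for every $\eta<0$.
\end{enumerate}
\end{theorem}

We do not decide the borderline cases between (1) and (2) in general. For algebraic boxes there are none.

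\begin{corollary}\label{cor:alg}
A box with algebraic edge lengths $l_1,\dots,l_d$ has Poissonian pair correlation if and only if
\begin{equation}\label{rank}
\dim_\QQ\sum_{i\in S}\QQ\,l_i^{-2}>\frac{\#S}{2}\qquad\text{for every non-empty }S\subseteq\{1,\dots,d\}.
\end{equation}
\end{corollary}

For example, the box with $l_i=2^{i/(2d)}$ has Poissonian pair correlation in every dimension $d\ge2$.

\begin{remark}
Suppose that $\alpha$ has no zero entry. Then $\alpha\in\D_2$ if and only if $\alpha_1/\alpha_2$ is neither rational nor Liouville, as in \cite{EMM2}. Likewise $\alpha\in\D_3$ if and only if this holds for all three ratios and $|\alpha\wedge k|\gg|k|^{-\kappa}$ for some $\kappa<2$ and all nonzero $k\in\ZZ^3$. The last condition is met as soon as one ratio has irrationality exponent less than $3$. Thus Theorem \ref{thm:BT} contains \cite[Theorem 1.1]{KMW}.
\end{remark}

Theorem \ref{thm:main} also gives the volume asymptotic for diagonal forms of any signature in $2d$ variables, on all intervals above the square-root scale.

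\begin{theorem}\label{thm:diag}
Let $\alpha,\alpha'\in\D_d$, let $Q(x,x')=Q_\alpha(x)+Q_{\alpha'}(x')$, and let $\Omega\subseteq\RR_{>0}^{2d}$ be a compact rectangle with non-empty interior. As $T\to\infty$ and $|I|T^{d-2}\to\infty$,
\[
\#\{v\in\ZZ^{2d}\cap T\Omega:Q(v)\in I\}=\vol\{v\in T\Omega:Q(v)\in I\}+o\big(|I|T^{2d-2}\big),
\]
uniformly in the position of the bounded interval $I$.
\end{theorem}

\subsection{Strategy of proof}
The proof does not use Ratner's theorems. Put
\[
\p(y,z)=(y_1z_1,\dots,y_dz_d),
\]
so that $\q_\alpha=\alpha\cdot\p$. We have to count the vectors $v$ for which $\p(v)$ lies in a thin convex set of volume about $T^d$. For fixed $y$ this is a lattice point problem in $z$. However, there are $T^d$ choices of $y$, each with a bounded expected number of solutions, so the errors are as large as the main term. Heath-Brown \cite{HB} met the same obstacle for the sequence $\alpha n^2$ modulo one. As in his work, we bound the errors by counting short lattice vectors.

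To get past the obstacle we use the one-parameter group
\begin{equation}\label{at}
a_t(y,z)=(e^{-t}y_1,y_2,\dots,y_d,\ e^tz_1,z_2,\dots,z_d),
\end{equation}
which preserves $\p$ and volume. If $e^t$ is a small power of $\log T$, then $a_t\Omega$ involves fewer values of $y$, and lattice point counting succeeds. We return to $t=0$ by showing that the \emph{fourth difference} in $t$ of the count in $a_t\Omega$ is small.

This difference is a sum, over the vectors $h=\p(v)$, of an oscillating sum over the divisors of $h_1$. We prove that the oscillating sum has mean square at most $(\log T)^\vep$. It vanishes unless $h_1$ is a product of two integers not much larger than $T$, and the argument of Erd\H os \cite{Erd} for the multiplication table shows that this is rare. The Cauchy--Schwarz inequality then saves a power of $\log T$.

The use of Cauchy--Schwarz on divisors near the square root is due to Hooley \cite{Ho1}. Our mean square estimate is modelled on the work of de la Bret\`eche and Tenenbaum \cite{BrT} on Hooley's $\Delta$-function \cite{Ho2} twisted by a character, which they applied to Ch\^atelet surfaces \cite{BrT2}. Our problem contains no character, and the role of the difference along $a_t$ is to supply the oscillation.

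\subsection{Outline of the paper}
In Section \ref{sec:equi} we state a general counting theorem for convex bodies, relate it to \eqref{Dio}, and prove a sieve bound. Section \ref{sec:delta} contains the mean square estimate. The counting theorem is proved in Section \ref{sec:count}. In Section \ref{sec:passage} we deduce Theorems \ref{thm:main}, \ref{thm:BT}(1) and \ref{thm:diag}, and verify \eqref{Dio} for algebraic boxes. Section \ref{sec:counter} gives the counter-examples that prove Theorem \ref{thm:BT}(2) and complete Corollary \ref{cor:alg}.

Throughout, $|\cdot|$ is the Euclidean norm of a vector or the length of an interval, $p$ is a prime, $\tau(n)$ is the number of divisors of $n$, and $\omega(n)$ is the number of its distinct prime factors. Estimates involving $\vep$ hold for every $\vep>0$, with implied constants that may depend on $\vep$.

\section{Equidistribution results}\label{sec:equi}

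\subsection{Preliminaries: lattice points in convex sets}
A \emph{body} is a compact convex set with non-empty interior that is symmetric about the origin.

\begin{lemma}\label{lem:gon}
Let $\Lambda$ be a lattice and $B$ a body in a Euclidean space of dimension $r$, with successive minima $\lambda_1\le\dots\le\lambda_r$. The following hold with implied constants depending only on $r$.
\begin{enumerate}
\item $\#(\Lambda\cap\rho B)\asymp\prod_{i\le r}\max(1,\rho/\lambda_i)$ for $\rho>0$. Moreover $\#(\Lambda\cap B)\gg\vol B/\covol\Lambda$, and the reverse inequality holds if $\Lambda\cap B$ spans the space.
\item If $\C$ is a convex subset of a translate of $2B$, and $0<\rho\le1$, then
\[
\left|\#(\Lambda\cap\C)-\frac{\vol\C}{\covol\Lambda}\right|\ll\prod_{i<r}\max(1,1/\lambda_i)\ll\rho^{1-r}\,\#(\Lambda\cap\rho B).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By reduction theory (see \cite{Cas}), $\Lambda$ has a basis $b_1,\dots,b_r$ such that the norm with unit ball $B$ satisfies $\|\sum x_ib_i\|\asymp\max_i\lambda_i|x_i|$. This gives (1). By Davenport's lemma \cite{Dav}, the number of integer points in a bounded convex set differs from its volume by $O(1)$ times the largest volume of a projection onto a proper coordinate subspace, a point having volume $1$. In the basis $b_i$ this is the first inequality in (2). The second follows from (1), since $\max(1,1/\lambda_i)\le\rho^{-1}\max(1,\rho/\lambda_i)$.
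\end{proof}

In particular, dilating a body by a bounded factor changes its number of lattice points by a bounded factor.

\subsection{Connection to convex bodies}
Fix $C\ge1$ and $0<\eta\le1$. We consider bodies $B\subseteq\RR^d$ with the following properties:
\begin{enumerate}
\item[(B1)] $C^{-1}T^d\le\vol B\le CT^d$;
\item[(B2)] $C^{-1}T^2\le\max_{h\in B}|h_i|\le CT^2$ for $1\le i\le d$;
\item[(B3)] $\#(\ZZ^d\cap W\cap B)\le CT^{s(W)-\eta}$ for every rational subspace $0\ne W\ne\RR^d$.
\end{enumerate}
A set is \emph{$B$-small} if it is convex and contained in a translate of $B$. Theorem \ref{thm:main} will be deduced from the next statement.

\begin{theorem}\label{thm:convex}
Let $T\ge3$ and let $B$ satisfy {\rm(B1)--(B3)}. For every $B$-small set $\C$ and every rectangle $\Omega\subseteq[-CT,CT]^{2d}$,
\[
\#\{v\in\ZZ^{2d}\cap\Omega:\p(v)\in\C\setminus\{0\}\}=\vol\{v\in\Omega:\p(v)\in\C\}+O_{d,C,\eta}\big(T^d(\log T)^{-1/(400d)}\big).
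\]
\end{theorem}

The bodies attached to $\q_\alpha$ are
\[
B_T(\alpha)=\{h\in\RR^d:|h|\le T^2,\ |\alpha\cdot h|\le T^{2-d}\}.
\]
If no $\alpha_i$ vanishes, they satisfy (B1) and (B2) with $C=C(\alpha)$, because $\alpha^\perp$ is not a coordinate hyperplane.

\begin{proposition}\label{prop:equiv}
A vector $\alpha\ne0$ belongs to $\D_d$ if and only if there are $C$ and $\eta$ such that $B_T(\alpha)$ satisfies {\rm(B3)} for all $T\ge1$.
\end{proposition}

\begin{proof}
Write $B=B_T(\alpha)$, $w=\dim W$ and $s=s(W)$. The $w$-dimensional volume of $W\cap B$ has order $T^{2w}\min(1,T^{-d}/|\alpha_W|)$.

Assume \eqref{Dio} with $\eta>0$. Since $|\alpha_W|\le|\alpha|$, we may take $\eta\le1$. In checking (B3) we may suppose that $\ZZ^d\cap W\cap B\ne\{0\}$ and replace $W$ by the span of this set, which does not increase $s$. Lemma \ref{lem:gon}(1) then gives
\[
\#(\ZZ^d\cap W\cap B)\ll T^{2w}\min(1,T^{-d}/|\alpha_W|)\,H(W)^{-1}.
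\]
If $2w<s$, this is $O(T^{s-1})$. Otherwise $\theta=(2w-s+\eta)/d$ lies in $(0,1]$, as $2w-s\le w\le d-1$. Using $\min(1,x)\le x^\theta$ we obtain the bound $T^{s-\eta}|\alpha_W|^{-\theta}H(W)^{-1}\ll T^{s-\eta}$.

Conversely, (B3) and Lemma \ref{lem:gon}(1) give $T^{2w}\min(1,T^{-d}/|\alpha_W|)\ll H(W)T^{s-\eta}$ for all $T\ge1$. If $W$ is large, this forces $\alpha_W\ne0$, and the choice $T^d=|\alpha|/|\alpha_W|$ yields \eqref{Dio}.
\end{proof}

For the rest of this section and in Section \ref{sec:count}, $B$ satisfies (B1)--(B3), $T$ is sufficiently large, and implied constants may depend on $d$, $C$ and $\eta$. For $y\in\NN^d$ put
\[
\Lambda_y=y_1\ZZ\times\dots\times y_d\ZZ .
\]

\begin{lemma}\label{lem:level}
Let $\C$ be $B$-small. For all $y\in\NN^d$, $\theta>0$ and $1\le i\le d$,
\begin{gather}
\#(\Lambda_y\cap\C)=\frac{\vol\C}{y_1\cdots y_d}+O(T^{d-\eta}),\label{level}\\
\vol\{h\in\C:|h_i|\le\theta T^2\}\ll\theta T^d,\label{slab}\\
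\int_\C\prod_{j=1}^d\big(T^2/|h_j|\big)^{1/(2d)}\,dh\ll T^d.\label{integrable}
\end{gather}
\end{lemma}

\begin{proof}
Let $\lambda_j$ be the successive minima of $B$ with respect to $\ZZ^d$, and let $W$ be the hyperplane spanned by independent vectors attaining the first $d-1$ of them. By Lemma \ref{lem:gon}(1) in $W$ and (B3), $\prod_{j<d}\max(1,1/\lambda_j)\ll T^{d-\eta}$. Passing to a sublattice does not decrease the minima, so \eqref{level} follows from Lemma \ref{lem:gon}(2).

By (B2), each section of $B$ by a hyperplane $h_i=\mathrm{const}$ is the base of a cone in $B$ of height at least $T^2/C$. Its $(d-1)$-dimensional volume is therefore $O(T^{d-2})$, which gives \eqref{slab}. The integrand in \eqref{integrable} is at most $\sum_j(T^2/|h_j|)^{1/2}$, so \eqref{integrable} follows from \eqref{slab} and (B1).
\end{proof}

\subsection{Averages of arithmetic functions}
Let $\F$ be the class of functions $F:\NN\to[0,\infty)$ such that $F(mn)\le\tau(m)^2F(n)$ whenever $\gcd(m,n)=1$. Put
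\[
M(F)=\frac1{\log T}\sum_{n\le T}\frac{F(n)}n,\qquad \ell(x)=\log\big(2+T^2/|x|\big).
\]
The Erd\H os--Hooley function $\Delta(n)=\max_u\#\{m\mid n:u<\log m\le u+1\}$ belongs to $\F$. It satisfies $\sum_{n\le x}\Delta(n)\ll x(\log x)^\vep$ for $x\ge2$, by \cite[Theorem 70]{HT} or the sharper \cite[Theorem 1]{KT}. Hence
\begin{equation}\label{Delta}
M(\Delta)\ll(\log T)^\vep .
\end{equation}
The following is a variant of the bounds of Shiu \cite{Shiu} and of Nair and Tenenbaum \cite{NT}. We can afford to lose $(\log T)^\vep$, which makes the proof short.

\begin{proposition}\label{prop:sieve}
Let $\C\subseteq[-T^3,T^3]^d$ be $B$-small. Uniformly for $F_1,\dots,F_d\in\F$,
\[
\sum_{\substack{h\in\ZZ^d\cap\C\\ h_1\cdots h_d\ne0}}\ \prod_{i=1}^dF_i(|h_i|)\,\ell(h_i)\ll\Big(\vol\C+\frac{T^d}{\log T}\Big)(\log T)^\vep\prod_{i=1}^dM(F_i).
\]
\end{proposition}

\begin{proof}
It suffices to prove the bound without the weights $\ell(h_i)$, but with $T^d(\log T)^{-d-1}$ in place of $T^d/\log T$. Indeed, the weights are $O(\log\log T)$ unless $|h_i|\le T^2(\log T)^{-d-1}$ for some $i$. Each of these $d$ conditions defines a $B$-small subset of $\C$ of volume $O(T^d(\log T)^{-d-1})$, by \eqref{slab}, on which the product of the weights is $O((\log T)^d)$.

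Put $u=(\vep/10d)\log\log T$, $x=T^{1/u}$ and $D=T^{\eta/(4d)}$, so that $x\le D^{1/2}$. Write $|h_i|=n_ib_i$, where $n_i$ has only prime factors $\le x$ and $b_i$ has none. Then $b_i$ has at most $3u$ prime factors counted with multiplicity, and so
\[
\prod_iF_i(|h_i|)\le2^{6du}\prod_iF_i(n_i)\le(\log T)^{\vep/2}\prod_iF_i(n_i).
\]

\emph{Case 1: all $n_i\le D$.} The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides weights $\kappa_m$, for $m\le D$, with $|\kappa_m|\le1$ and $0\le\sum\kappa_m/m\ll1/\log x$. For every integer $b$ the sum $\sum_{m\mid b}\kappa_m$ is non-negative, and it is at least $1$ if $b$ has no prime factor $\le x$. Apply these weights to each $h_i/n_i$ and use \eqref{level}. The number of $h$ with given $n_1,\dots,n_d$ is
\[
\ll\frac{\vol\C}{n_1\cdots n_d(\log x)^d}+D^dT^{d-\eta}\le\frac1{n_1\cdots n_d}\Big(\frac{u^d\vol\C}{(\log T)^d}+T^{d-\eta/2}\Big).
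\]
Summing over the $n_i$ gives the required bound.

\emph{Case 2: some $n_i>D$.} Here we use $F_j(|h_j|)\le\tau(|h_j|)^2F_j(1)$ and $F_j(1)\le M(F_j)\log T$. It is enough to show that the sum of $\prod_j\tau(|h_j|)^2$ over these $h$ is $O_A(T^d(\log T)^{-A})$ for every $A$.

A positive integer $n\le T^3$ is a product of $O(1)$ primes and $O(1)$ integers not exceeding $D$. Hence $\tau(n)\ll\tau(m)^{O(1)}$ for some divisor $m\le D$ of $n$. By \eqref{level}, the sum of $\prod_j\tau(|h_j|)^4$ over all $h\in\ZZ^d\cap\C$ with nonzero entries is therefore
\[
\ll T^d\Big(\sum_{m\le D}\frac{\tau(m)^{O(1)}}m\Big)^d\ll T^d(\log T)^{O(1)}.
\]
If $n_i>D$, then $h_i$ has a divisor $m\in(D^{1/2},D]$ whose prime factors are all $\le x$. Take $\sigma=A'/\log x$ with $A'$ fixed. By \eqref{level} and Rankin's trick, the number of such $h$ is
\[
\ll T^d\sum_m\frac1m\le T^dD^{-\sigma/2}\prod_{p\le x}(1-p^{\sigma-1})^{-1}\ll_{A'}T^de^{-A'\eta u/(8d)}\log T .
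\]
For large $A'$ this saves any prescribed power of $\log T$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Upper bounds for averages of an oscillating $\Delta$-function}\label{sec:delta}

For $L\ge1$ and $n\in\NN$ define
\begin{equation}\label{fn}
w(u)=\sum_{j=0}^4(-1)^j\binom4j\one_{[jL,\infty)}(u),\qquad f_n(u)=\sum_{m\mid n}w(u-\log m).
\end{equation}
The step function $w$ is supported on $[0,4L]$ and has total variation $16$. For coprime $n,n'$ we have $f_{nn'}(u)=\sum_{m\mid n'}f_n(u-\log m)$. Hence the function
\[
F_k(n)=\|f_n\|_k^2
\]
belongs to $\F$, where $\|\cdot\|_k$ is the norm of $L^k(\RR)$. In this section implied constants depend only on $k$.

\begin{theorem}\label{thm:osc}
Let $k\ge6$ be even and put $\beta=16^{1/k}$. For all $T\ge3$ and $L\ge1$,
\[
M(F_k)\ll L^9(\log T)^{\beta-1}.
\]
\end{theorem}

What matters is that $\beta\to1$ as $k\to\infty$. As in \cite{HT,BrT}, we introduce the prime factors gradually and derive a differential inequality.

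\subsection{Smooth weights on the primes}
Fix a smooth non-increasing function $\psi$ on $\RR$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. Put $\phi(t)=-t\psi'(t)\ge0$. For $X\ge1$ let
\[
g_X(n)=\prod_{p\mid n}\frac{\psi(\log p/X)}p\quad\text{if $n$ is squarefree},\qquad g_X(n)=0\quad\text{otherwise},
\]
and let $\mu_X$ be the measure giving mass $\phi(\log p/X)/p$ to each point $\log p$. Finally, set
\[
E_X(n)=\frac{\|f_n\|_2^2}X+\frac{\tau(n)^2}{X^3}.
\]

\begin{lemma}\label{lem:E}
For $X\ge1$ we have $\sum_ng_X(n)\tau(n)^2\ll X^4$ and $\sum_ng_X(n)E_X(n)\ll L^3X$.
\end{lemma}

\begin{proof}
The first bound follows from Mertens' theorem. For the second, recall that $\sum_{p\le x}\cos(t\log p)/p=\log|\zeta(1+1/\log x+it)|+O(1)$ and that $|\zeta(\sigma+it)|\ll|t|^{-1}+\log(2+|t|)$ for $\sigma\ge1$. Therefore
\[
\sum_ng_X(n)\Big|\sum_{m\mid n}m^{-it}\Big|^2\le\exp\Big(\sum_{p\le e^{2X}}\frac{2+2\cos(t\log p)}p\Big)\ll X^2\big(t^{-2}+\log^2(2+|t|)\big).
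\]
The Fourier transform of $w$ has modulus $|1-e^{-itL}|^4/|t|\ll\min(L^4|t|^3,|t|^{-1})$. Plancherel's theorem now gives $\sum_ng_X(n)\|f_n\|_2^2\ll L^3X^2$.
\end{proof}

\subsection{The effect of one more prime}

\begin{lemma}\label{lem:step}
There is $X_0=X_0(k)\ge1$ such that for $X\ge X_0L^2$ and all $n\in\NN$,
\[
\sum_{p\nmid n}\frac{\phi(\log p/X)}pF_k(np)\le\beta F_k(n)+O\big(X^{2/k}E_X(n)\big).
\]
\end{lemma}

\begin{proof}
Write $f=f_n$, $f^v(u)=f(u-v)$, $\mu=\mu_X$ and $E=E_X(n)$. Let $\nu$ be the probability measure $\phi(v/X)\,dv/v=-X^{-1}\psi'(v/X)\,dv$ on $[X,2X]$. By the prime number theorem and partial summation, $\mu(J)=\nu(J)+O(X^{-4})$ for every interval $J$. So for any compactly supported step function $G$,
\begin{equation}\label{PNT}
\int G\,d\mu=\int G\,d\nu+O\big(X^{-4}\operatorname{Var}G\big).
\end{equation}
Since $\operatorname{Var}(f^2)\ll\tau(n)^2$ and $\nu$ has density $O(1/X)$, we get
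\begin{equation}\label{square}
\sup_u\int f(u\pm v)^2\,d\mu(v)\ll E .
\end{equation}
Next, $\int w(u\pm v)\,d\nu(v)$ is, up to sign, a fourth difference of $\psi$ with step $L/X$. It is therefore $O(L^4/X^4)=O(X^{-2})$. By \eqref{PNT} the same bound holds with $\mu$ in place of $\nu$. As a function of $u$, the integral against $\mu$ is supported on an interval of length $O(X)$, so its $L^k$-norm is $O(X^{-3/2})$. Summing over the divisors of $n$ gives
\begin{equation}\label{linear}
\Big\|\int f(\,\cdot\pm v)\,d\mu(v)\Big\|_k\ll\tau(n)X^{-3/2}\le E^{1/2}.
\end{equation}

As $k$ is even,
\[
\int\|f+f^v\|_k^k\,d\mu(v)=2\mu(\RR)\|f\|_k^k+\sum_{j=1}^{k-1}\binom kj\iint f(u)^{k-j}f(u-v)^j\,du\,d\mu(v).
\]
By \eqref{linear} and H\"older's inequality, the terms $j=1$ and $j=k-1$ are $O(\|f\|_k^{k-1}E^{1/2})$. For $2\le j\le k-2$ we use $|a|^{k-j}|b|^j\le a^{k-2}b^2+a^2b^{k-2}$ and \eqref{square}. These terms are
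\[
\ll E\,\|f\|_{k-2}^{k-2}\le E\,\big(\|f\|_2^2\big)^{\frac2{k-2}}\big(\|f\|_k^k\big)^{\frac{k-4}{k-2}}\le\big(XE^{k/2}\big)^{\frac2{k-2}}\big(\|f\|_k^k\big)^{\frac{k-4}{k-2}},
\]
by H\"older's inequality and $\|f\|_2^2\le XE$. By Young's inequality, the whole sum over $j$ is at most $\frac12\|f\|_k^k+O(XE^{k/2})$. Since $\mu(\RR)=1+O(X^{-4})$, for large $X_0$ we obtain
\[
\int\|f+f^v\|_k^k\,d\mu(v)\le3\|f\|_k^k+O(XE^{k/2}).
\]
One more application of H\"older's inequality yields
\[
\int\|f+f^v\|_k^2\,d\mu(v)\le\mu(\RR)^{1-2/k}\Big(3^{2/k}F_k(n)+O(X^{2/k}E)\Big).
\]
For large $X_0$ we have $\mu(\RR)^{1-2/k}3^{2/k}\le4^{2/k}=\beta$. The lemma follows, because $f_{np}=f+f^{\log p}$ when $p\nmid n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:osc}]
The function $S(X)=\sum_ng_X(n)F_k(n)$ is smooth and non-decreasing, and
\[
XS'(X)=\sum_ng_X(n)\sum_{p\nmid n}\frac{\phi(\log p/X)}pF_k(np).
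\]
Put $X_1=X_0L^2$. For $X\ge X_1$, Lemmas \ref{lem:E} and \ref{lem:step} give $XS'(X)\le\beta S(X)+O(L^3X^{1+2/k})$, that is,
\[
\big(X^{-\beta}S(X)\big)'\le O\big(L^3X^{2/k-\beta}\big).
\]
The right side is integrable on $[1,\infty)$, since $\beta>1+2/k$. Also $F_k(n)\le\|w\|_k^2\tau(n)^2$, so $S(X_1)\ll LX_1^4\ll L^9$. Hence $S(X)\ll L^9X^\beta$ for all $X\ge1$.

Every $n$ is a product of coprime integers $n_1n_2$, with $n_1$ squarefree and $n_2$ squarefull. The sum of $\tau(n_2)^2/n_2$ over squarefull $n_2$ converges, and $g_{\log T}(n_1)=1/n_1$ for $n_1\le T$. As $F_k\in\F$, we conclude that $\sum_{n\le T}F_k(n)/n\ll S(\log T)\ll L^9(\log T)^\beta$.
\end{proof}

\section{Counting along the orbits of $a_t$}\label{sec:count}

In this section we prove Theorem \ref{thm:convex}.

\subsection{Reduction to positive coordinates}
Suppose that $h=\p(v)$ has exactly $s$ nonzero entries, where $1\le s\le d-1$. The differences of points of $\C$ lie in $2B$. So (B3), applied to coordinate subspaces, shows that there are $O(T^{s-\eta})$ such $h\in\ZZ^d\cap\C$. By the divisor bound, each comes from $O(T^{d-s+\eta/2})$ vectors $v\in\ZZ^{2d}\cap\Omega$. These vectors are negligible.

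Changing the signs of coordinates of $v$ reflects $B$ and $\C$ in coordinate hyperplanes, and this preserves (B1)--(B3). We may therefore assume that
\[
\Omega=\{(y,z):y_i\in U_i,\ z_i\in V_i\ \text{for all }i\},\qquad U_i,V_i\subseteq(0,CT],\qquad\C\subseteq(0,C^2T^2]^d .
\]
Keeping $\C$ fixed, write
\[
\N(\Omega)=\#\{v\in\ZZ^{2d}\cap\Omega:\p(v)\in\C\},\qquad\V(\Omega)=\vol\{v\in\Omega:\p(v)\in\C\}.
\]
For $0<x\le C^2T^2$ define the interval
\[
J_i(x)=\{u\in\RR:e^u\in U_i,\ xe^{-u}\in V_i\},
\]
which has length at most $\log(C^2T^2/x)$. For integers $n$ in this range put $r_i(n)=\#\{m\mid n:\log m\in J_i(n)\}$, so that
\begin{equation}\label{ri}
r_i(n)\ll\Delta(n)\,\ell(n).
\end{equation}
With $a_t$ as in \eqref{at} we have
\begin{gather}
\N(a_t\Omega)=\sum_{h\in\ZZ^d\cap\C}\#\{m\mid h_1:\log m+t\in J_1(h_1)\}\prod_{i=2}^dr_i(h_i),\label{Nformula}\\
\V(a_t\Omega)=\V(\Omega)=\int_\C\prod_{i=1}^d|J_i(h_i)|\,dh.\label{Vformula}
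\end{gather}
Our parameters are
\[
L=\frac{\log\log T}{320},\qquad K=Ce^{4L+1}\asymp(\log T)^{1/80},\qquad Z=T\log T,\qquad\theta=\frac1{\log T}.
\]

\subsection{Counting with few values of $y$}

\begin{proposition}\label{prop:few}
Let $1/\log T\le\sigma\le1$, and let $\Y\subseteq\NN^d\cap[1,Z]^d$ satisfy $\#\Y\ll\sigma T^d$. For each $y\in\Y$ let $\C_y\subseteq\prod_i[0,y_iZ]$ be $B$-small. Then
\[
\sum_{y\in\Y}\left|\#(\Lambda_y\cap\C_y)-\frac{\vol\C_y}{y_1\cdots y_d}\right|\ll\sigma^{1/d}\,T^d(\log T)^\vep .
\]
\end{proposition}

\begin{proof}
The set $\C_y$ lies in a translate of $2B_y$, where $B_y$ is the body $\{h\in B:|h_i|\le y_iZ\text{ for all }i\}$. Take $\rho=\sigma^{1/d}$. By Lemma \ref{lem:gon}(2), the sum is
\[
\ll\rho^{1-d}\,\#\{(y,h):y\in\Y,\ h\in\Lambda_y\cap\rho B_y\}.
\]
There are $O(\rho^dT^d)$ pairs with $h=0$. If $h$ has exactly $s$ nonzero entries, with $1\le s\le d-1$, then (B3) leaves $O(T^{s-\eta})$ choices for $h$, and each allows $O(T^{d-s+\eta/2})$ choices for $y$.

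If no entry of $h$ vanishes, then $y_i$ is a divisor of $h_i$ in $[|h_i|/Z,Z]$. There are $O(\Delta(|h_i|)\ell(h_i)\log\log T)$ such divisors. By Proposition \ref{prop:sieve} for the set $\rho B$ and by \eqref{Delta}, the number of these pairs is $O(\rho^dT^d(\log T)^\vep)$. The total is $O(\rho T^d(\log T)^\vep)$.
\end{proof}

\begin{corollary}\label{cor:far}
For $L\le t\le4L+1$ we have $\N(a_t\Omega)=\V(\Omega)+O\big(T^d(\log T)^{-1/(320d)+\vep}\big)$.
\end{corollary}

\begin{proof}
Let $\Y$ be the set of $y\in\NN^d$ with $y_1\le Ce^{-t}T$ and $y_i\le CT$ for $i\ge2$. Let $\C_y$ be the set of $h\in\C$ with $(y,h_1/y_1,\dots,h_d/y_d)\in a_t\Omega$. Since $KT\le Z$, Proposition \ref{prop:few} applies with $\sigma=e^{-L}$. Up to the stated error, $\N(a_t\Omega)$ equals
\[
\sum_{y\in\Y}\frac{\vol\C_y}{y_1\cdots y_d}=\int_\C\prod_{i=1}^d\Big(\sum_{y_i\in\NN\cap Y_i}\frac1{y_i}\Big)dh,
\]
where $Y_1=\exp(J_1(h_1)-t)$ and $Y_i=\exp J_i(h_i)$ for $i\ge2$.

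Each $Y_i$ is an interval contained in $[h_i/Z,\infty)$, and $\int_{Y_i}dy/y=|J_i(h_i)|\ll(T^2/h_i)^{1/(2d)}$. The sum over $y_i$ differs from this integral by at most $Z/h_i$ if $h_i\ge Z$, and by at most $1+\log(Z/h_i)$ otherwise. In both cases the difference is $O((Z/h_i)^{1/(2d)})$. By \eqref{integrable}, replacing all the sums by integrals costs $O((Z/T^2)^{1/(2d)}T^d)$. Now use \eqref{Vformula}.
\end{proof}

\subsection{The multiplication table}
Let $\mathcal M$ be the set of products of two positive integers not exceeding $KT$.

\begin{lemma}\label{lem:table}
We have
\[
\sum_{\substack{h\in\ZZ^d\cap\C\\h_1\in\mathcal M}}\ \prod_{i=2}^dr_i(h_i)\ll T^d(\log T)^{-1/(40d)+\vep}.
\]
\end{lemma}

\begin{proof}
Let $\omega_2(n)=\sum_p\min(v_p(n),2)$, where $v_p$ is the $p$-adic valuation. Then $\omega(m)+\omega(m')\le\omega_2(mm')$ for all $m,m'$. The function $F=(4/3)^{\omega_2}$ belongs to $\F$, and $M(F)\ll(\log T)^{1/3}$. By \eqref{ri}, \eqref{Delta} and Proposition \ref{prop:sieve}, the terms with $\omega_2(h_1)\ge\frac43\log\log T$ contribute
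\[
\ll T^d(\log T)^{\frac13-\frac43\log\frac43+\vep}\le T^d(\log T)^{-\frac1{20}+\vep}.
\]

In every other term, $h_1$ has a divisor $y_1$ with $h_1/y_1\le KT$ that belongs to
\[
\mathcal E=\{m\le KT:\omega(m)\le\tfrac23\log\log T\}.
\]
The standard bound $\sum_{m\le x}(2/3)^{\omega(m)}\ll x(\log x)^{-1/3}$ gives
\[
\#\mathcal E\ll KT(\log T)^{\frac23\log\frac32-\frac13}\le KT(\log T)^{-\frac1{20}}.
\]
Thus $K\,\#\mathcal E\ll\sigma T$ with $\sigma=(\log T)^{-1/40}$. The terms in question contribute at most $\sum_{y\in\Y}\#(\Lambda_y\cap\C_y)$, where now
\[
\Y=\mathcal E\times(\NN\cap[1,CT])^{d-1},\qquad\C_y=\{h\in\C:h_1\le KTy_1,\ h_i\le CTy_i\ (i\ge2)\}.
\]
By \eqref{slab},
\[
\vol\C_y\ll T^{d-1}\min(Ky_1,y_2,\dots,y_d)\le T^{d-1}(Ky_1\cdots y_d)^{1/d}.
\]
The sum of $m^{1/d-1}$ over any $n$ distinct positive integers is $O(n^{1/d})$. Hence
\[
\sum_{y\in\Y}\frac{\vol\C_y}{y_1\cdots y_d}\ll T^{d-1}\big(K\,\#\mathcal E\cdot T^{d-1}\big)^{1/d}\ll\sigma^{1/d}T^d .
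\]
Proposition \ref{prop:few} completes the proof.
\end{proof}

\subsection{The fourth difference}

\begin{proposition}\label{prop:diff}
We have
\[
\frac1\theta\int_0^\theta\ \sum_{j=0}^4(-1)^j\binom4j\N(a_{t+jL}\Omega)\,dt\ll T^d(\log T)^{-1/(80d)+\vep}.
\]
\end{proposition}

\begin{proof}
Insert \eqref{Nformula} and consider a single $h$. We may suppose that $J_1(h_1)$ is non-empty, with endpoints $u_1\le u_2$. By \eqref{fn}, for all but finitely many $t$,
\[
\sum_{j=0}^4(-1)^j\binom4j\#\{m\mid h_1:\log m+t+jL\in J_1(h_1)\}=f_{h_1}(u_2-t)-f_{h_1}(u_1-t).
\]
For $0\le t\le\theta$ the left side vanishes unless $h_1\in\mathcal M$. By H\"older's inequality, the average of the right side over $[0,\theta]$ has modulus at most $2\theta^{-1/k}\|f_{h_1}\|_k$, for any even $k\ge6$. By Cauchy--Schwarz, the quantity to be estimated is at most
\[
2\theta^{-1/k}\Bigg(\sum_{h\in\ZZ^d\cap\C}F_k(h_1)\prod_{i=2}^dr_i(h_i)\Bigg)^{1/2}\Bigg(\sum_{\substack{h\in\ZZ^d\cap\C\\h_1\in\mathcal M}}\ \prod_{i=2}^dr_i(h_i)\Bigg)^{1/2}
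\]
in absolute value. The first sum is $O_k(T^d(\log T)^{\beta-1+\vep/2})$ with $\beta=16^{1/k}$, by \eqref{ri}, \eqref{Delta}, Proposition \ref{prop:sieve} and Theorem \ref{thm:osc}. The second is bounded by Lemma \ref{lem:table}. It remains to take $k$ large in terms of $\vep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
In Proposition \ref{prop:diff}, evaluate the terms $j=1,\dots,4$ by Corollary \ref{cor:far}. Their coefficients add up to $-1$, so
\begin{equation}\label{averaged}
\frac1\theta\int_0^\theta\N(a_t\Omega)\,dt=\V(\Omega)+O\big(T^d(\log T)^{-1/(400d)}\big).
\end{equation}
For an interval $U\subseteq\RR_{>0}$ put $U^+=\bigcup_{|t|\le\theta}e^tU$ and $U^-=\bigcap_{|t|\le\theta}e^tU$. Let $\Omega^\pm$ be obtained from $\Omega$ by replacing $U_1,V_1$ with $U_1^\pm,V_1^\pm$. Then $a_t\Omega^-\subseteq\Omega\subseteq a_t\Omega^+$ for $0\le t\le\theta$. These replacements change $|J_1(h_1)|$ by $O(\theta)$, so $\V(\Omega^\pm)=\V(\Omega)+O(\theta T^d)$ by \eqref{Vformula} and \eqref{integrable}. Applying \eqref{averaged} to $\Omega^\pm$, with $3C$ in place of $C$, gives matching upper and lower bounds for $\N(\Omega)$.
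\end{proof}

\section{Passage to quadratic forms and eigenvalues}\label{sec:passage}

From now on implied constants may depend on $\alpha$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Split $I$ into at most $1+|I|T^{d-2}$ intervals $I'$ of length at most $T^{2-d}$. Each set $\{h\in[-T^2,T^2]^d:\alpha\cdot h\in I'\}$ is $B$-small for $B=2\sqrt d\,B_T(\alpha)$. By Proposition \ref{prop:equiv} and Lemma \ref{lem:gon}(1), this body satisfies (B1)--(B3) with $C$ and $\eta$ depending only on $\alpha$. Apply Theorem \ref{thm:convex} to each set and add the results.
\end{proof}

A \emph{cell} is a set $\{(x,x')\in\RR^{2d}:(x'-x,x'+x)\in\Omega\}$, where $\Omega$ is a rectangle. We call a pair $(m,m')\in\ZZ^{2d}$ \emph{off-diagonal} if $|m_i|\ne|m_i'|$ for some $i$.

\begin{lemma}\label{lem:cell}
Let $\alpha\in\D_d$. Let $\mathcal P$ be a cell whose points have size $O(T)$, and let $I$ be an interval of length $O(T^{2-d})$. Then the number of off-diagonal pairs in the set
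\[
\{(x,x')\in\mathcal P:Q_\alpha(x')-Q_\alpha(x)\in I\}
\]
differs from its volume by $O(T^d(\log T)^{-1/(400d)})$.
\end{lemma}

\begin{proof}
The map $(m,m')\mapsto(y,z)=(m'-m,m'+m)$ identifies off-diagonal pairs with non-trivial vectors satisfying $y\equiv z\pmod2$. The indicator function of this congruence is
\[
\prod_{i=1}^d\big(1-\one_{2\mid y_i}-\one_{2\mid z_i}+2\cdot\one_{2\mid y_i}\one_{2\mid z_i}\big).
\]
Expand the product and halve the variables that are required to be even. Each term becomes a count for a form $\q_{\alpha'}$ with $\alpha_i'=c_i\alpha_i$ and $c_i\in\{1,2,4\}$. The map $h\mapsto(c_ih_i)_i$ embeds $\ZZ^d\cap B_T(\alpha')$ in $\ZZ^d\cap4B_T(\alpha)$ and preserves $\dim W$ and $s(W)$. So $\alpha'\in\D_d$ by Proposition \ref{prop:equiv}, and Theorem \ref{thm:main} applies with a constant multiple of $T$. The main terms add up to $(1-\frac12-\frac12+\frac24)^d=2^{-d}$ times the volume in the variables $(y,z)$. This is the volume in the variables $(x,x')$.
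\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BT}(1)]
Put $T=X^{1/d}$ and $\delta=(\log T)^{-1/(1000d^2)}$. By dyadic summation it suffices to show, for large $X$, that
\[
A=\{(x,x')\in\RR^{2d}_{>0}:X/2<\xi(x)\le X,\ \xi(x')-\xi(x)\in I\}
\]
contains $X|I|/2+O(\delta X)$ off-diagonal pairs.

Let $C_1$ be a large constant. Define $A^+$ by relaxing, and $A^-$ by tightening, the three conditions in the definition of $A$: positivity by $C_1\delta T$, the bounds on $\xi(x)$ by $C_1\delta X$, and the endpoints of $I$ by $C_1\delta$. The function $\xi$ sends Lebesgue measure on each orthant to Lebesgue measure on $\RR_{>0}$. Thus, once one of $x,x'$ is fixed, the other ranges over a set of volume $O(1)$. So the part of $A^+$ where some coordinate is $O(\delta T)$ has volume $O(\delta X)$, and
\[
\vol A^\pm=X|I|/2+O(\delta X).
\]

Partition $\RR^{2d}$ into cells given by cubes of side $\delta T$. At most $O(\delta^{-2d})$ of them meet $A$. On such a cell the mean value theorem gives
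\[
\xi(x')-\xi(x)=\gamma\,(1+O(\delta))\,\big(Q_\alpha(x')-Q_\alpha(x)\big),
\]
with a constant $\gamma\asymp T^{d-2}$ depending on the cell. For $C_1$ large there are therefore sets $G^\pm$ with $A^-\subseteq G^-\subseteq A\subseteq G^+\subseteq A^+$, each a disjoint union of $O(\delta^{-2d})$ sets of the kind in Lemma \ref{lem:cell}. That lemma counts the off-diagonal pairs in $G^\pm$ with total error
\[
\ll\delta^{-2d}X(\log T)^{-1/(400d)}=X(\log T)^{-1/(2000d)}\le\delta X.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diag}]
Write $\Omega=\Omega_1\times\Omega_1'$. Let $\nu$ and $\nu_0$ be the images under $Q_\alpha$ of counting measure on $\ZZ^d\cap T\Omega_1$ and of Lebesgue measure on $T\Omega_1$. Define $\nu'$ and $\nu_0'$ likewise from $\alpha'$ and $\Omega_1'$. The density of $\nu_0$ is $T^{d-2}g(\,\cdot/T^2)$, where $g$ is a convolution of $d\ge2$ bounded functions of compact support. So $g$ is uniformly continuous, and the same holds for $\nu_0'$. Comparing Riemann sums with integrals, we see that the convolution of $\nu-\nu_0$ or $\nu'-\nu_0'$ with $\nu_0$, $\nu_0'$ or their reflections is uniformly $o(T^{2d-2})$.

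Fix $R\ge1$, and let $\chi$ be the uniform probability density on $[0,RT^{2-d}]$. Then $\|\nu*\chi\|_2^2$ is the sum, over $m,m'\in\ZZ^d\cap T\Omega_1$, of a tent function of height $T^{d-2}/R$ evaluated at $Q_\alpha(m')-Q_\alpha(m)$. The terms $m=m'$ contribute $O(T^{2d-2}/R)$. For the other terms, write the tent function as a superposition of indicator functions of intervals, and apply Lemma \ref{lem:cell} to cells of side $\delta T$ as above. The cells that meet the boundary of $T\Omega_1\times T\Omega_1$ carry volume $O_R(\delta T^d)$. So these terms contribute $\|\nu_0*\chi\|_2^2+o(T^{2d-2})$. Together with the first paragraph, this gives
\[
\|(\nu-\nu_0)*\chi\|_2^2\ll T^{2d-2}/R
\]
when $T$ is large in terms of $R$, and similarly for $\nu'$. Now
\[
\nu*\nu'-\nu_0*\nu_0'=(\nu-\nu_0)*(\nu'-\nu_0')+(\nu-\nu_0)*\nu_0'+\nu_0*(\nu'-\nu_0').
\]
By Cauchy--Schwarz, the convolution of this measure with $\chi*\chi$ is uniformly $O(T^{2d-2}/R)$. Integrate it over intervals whose endpoints differ from those of $I$ by at most $2RT^{2-d}$. Since $\nu_0*\nu_0'$ has density $O(T^{2d-2})$, we find
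\[
(\nu*\nu')(I)-(\nu_0*\nu_0')(I)\ll\big(|I|/R+RT^{2-d}\big)T^{2d-2}.
\]
As $R$ is arbitrary, the theorem follows.
\end{proof}

To verify \eqref{Dio} we use Schmidt's theorem \cite{Sch}: if $\gamma_1,\dots,\gamma_r$ are real algebraic numbers, linearly independent over $\QQ$, then
\begin{equation}\label{Schmidt}
|\gamma\cdot k|\gg_{\gamma,\vep}|k|^{-(r-1)-\vep}\qquad(0\ne k\in\ZZ^r).
\end{equation}

\begin{proposition}\label{prop:alg}
If $l_1,\dots,l_d>0$ are algebraic and satisfy \eqref{rank}, then $\alpha=(\pi^2/l_i^2)_i$ belongs to $\D_d$. So does almost every $\alpha\in\RR^d$.
\end{proposition}

\begin{proof}
Let $S$ be a set of $s\ge1$ indices, and let $\ZZ^S\subseteq\ZZ^d$ be the corresponding coordinate lattice. Let $r$ be the rank of $\sum_{i\in S}\ZZ\alpha_i$, so that $2(s-r)\le s-1$. Take $T^{-1}\le\rho\le1$. By \eqref{Schmidt} for a basis of $\sum_{i\in S}\ZZ l_i^{-2}$, the distinct values of $\alpha\cdot h$ with $h\in\ZZ^S$ and $|h|\le\rho T^2$ are $\gg(\rho T^2)^{1-r}T^{-\vep}$ apart. Each value is taken $O((\rho T^2)^{s-r})$ times. Hence
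\begin{equation}\label{algcount}
\#(\ZZ^S\cap\rho B_T(\alpha))\ll(\rho T^2)^{s-r}\big(1+\rho T^{2-d}(\rho T^2)^{r-1}T^\vep\big)\ll T^{s-1}+\rho^sT^{2s-d+\vep}.
\end{equation}
With $\rho=1$ this gives (B3) for all $W$ with $s(W)<d$. If $s(W)=d$ and $\dim W\le d-1$, then Lemma \ref{lem:gon}(1) in $W$ and \eqref{algcount} with $\rho=T^{-1/d}$ give
\[
\#(\ZZ^d\cap W\cap B_T(\alpha))\ll\rho^{1-d}\big(T^{d-1}+\rho^dT^{d+\vep}\big)\ll T^{d-1/d+\vep}.
\]
So $\alpha\in\D_d$ by Proposition \ref{prop:equiv}. For almost every $\alpha$, the Borel--Cantelli lemma gives \eqref{Schmidt} for every subvector $(\alpha_i)_{i\in S}$, and the same argument applies with $r=s$.
\end{proof}

\section{Counter-examples}\label{sec:counter}

We now show that a large subspace that is nearly orthogonal to $\alpha$ produces too many close pairs of eigenvalues.

\begin{proof}[Proof of Theorem \ref{thm:BT}(2)]
Let $W$ be large, and put $w=\dim W$ and $s=s(W)$. Let $R\in\NN$ and $T\ge1$. For $y\in\NN^d\cap[T,2T]^d$, the lattice $W\cap\Lambda_y$ has index at most $(2T)^s$ in $W\cap\ZZ^d$. By Lemma \ref{lem:gon}(1),
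\begin{equation}\label{many}
\#\{h\in W\cap\Lambda_y:|h|\le RT^2\}\gg_d\frac{R^wT^{2w-s}}{H(W)}.
\end{equation}
Given a nonzero $h$ in this set, put $z_i=h_i/y_i$ and
\[
m=(R+1)y-z,\qquad m'=(R+1)y+z.
\]
Since $|z_i|\le RT$, these are distinct vectors in $\NN^d$ of size $O_R(T)$. Different $(y,h)$ give different pairs $(m,m')$, and
\begin{equation}\label{close}
|Q_\alpha(m')-Q_\alpha(m)|=4(R+1)\,|\alpha\cdot h|\le4R(R+1)\,|\alpha_W|\,T^2 .
\end{equation}

Suppose that $\alpha_W=0$. As $2w\ge s$, we can fix $R$ so that the count in \eqref{many} is at least $2$ for all $T$ and $y$. We get $\gg T^d$ pairs with $\xi(m)=\xi(m')\ll T^d$. So $\liminf\mathcal R(X,I)$ has a positive lower bound that is independent of the interval $I\ni0$, and the pair correlation is not Poissonian.

Suppose next that $\alpha_W\ne0$ for all large $W$, but that \eqref{Dio} fails for some $\eta<0$. Take a sequence of large $W$ with $H(W)^d|\alpha_W|^{2w-s+\eta}\to0$. Since $H(W)\ge1$ and $|\alpha_W|\le|\alpha|$, we have $|\alpha_W|\to0$. Choose $R=1$ and $T=|\alpha_W|^{-1/d}$. Then $H(W)\le T^{2w-s+\eta}$ eventually, so \eqref{many} yields $\gg T^{d+|\eta|}$ pairs. By \eqref{close} they all satisfy $\xi(m)\ll T^d$ and $\xi(m')-\xi(m)=O(1)$. Hence $\limsup\mathcal R(X,I)=\infty$ for some bounded interval $I$.
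\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
If \eqref{rank} holds, apply Proposition \ref{prop:alg} and Theorem \ref{thm:BT}(1). If it fails for a set $S$, let $W$ be spanned by the vectors $h\in\ZZ^S$ with $\alpha\cdot h=0$. Then $2\dim W\ge\#S\ge s(W)$ and $\alpha_W=0$. So $W$ is large, and Theorem \ref{thm:BT}(2) shows that the pair correlation is not Poissonian.
\end{proof}

For a concrete example, take the four-dimensional box with
\[
(l_1^{-2},l_2^{-2},l_3^{-2},l_4^{-2})=(1,\ \sqrt2,\ 1+\sqrt2,\ 2+\sqrt2).
\]
Every ratio $\alpha_i/\alpha_j$ with $i\ne j$ is a quadratic irrational, and every face of dimension two or three has Poissonian pair correlation. The box itself does not, since \eqref{rank} fails for $S=\{1,2,3,4\}$. Thus Diophantine conditions on the individual ratios, which suffice in \cite{EMM2} and \cite{KMW}, no longer suffice in dimension four.

\end{document}
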